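\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\reg}[1]{\mathsf{#1}}
\newcommand{\negl}{\mathrm{negl}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\Com}{\mathsf{Com}}
\newcommand{\Acc}{\mathsf{Acc}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\Est}{\mathsf{Est}}
\newcommand{\Spot}{\mathsf{Spot}}
\newcommand{\Test}{\mathsf{Test}}
\newcommand{\Good}{\mathrm{Good}}
\newcommand{\SWAP}{\mathrm{SWAP}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
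\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dec}{dec}
\DeclareMathOperator{\E}{\mathbb{E}}

\title{Succinct Arguments for QMA from One-Way Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct succinct arguments for QMA from one-way functions, and more generally from any succinct quantum state commitment, a ``Microcrypt'' primitive that also follows from pseudorandom unitaries. The protocol is in the plain model, has three messages and public coins, and uses the commitment as a black box. The best previous constructions needed collapsing hash functions [Bartusek and Malavolta, 2026], a random oracle [Chiesa and Hu, 2026], or the quantum PCP conjecture [Gunn, Ju, Ma, and Zhandry, STOC 2023].

The main new tool is an \emph{idealization theorem}: a linear inequality between the acceptance probabilities of efficient experiments holds for real commitments whenever it holds, on every input state, with the committed messages kept in trusted storage. It lets us analyze, without a random oracle, a protocol in which the verifier hands a commitment back to the prover.
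\end{abstract}

\tableofcontents
\clearpage

\section{Introduction}

In a succinct argument, a prover convinces a verifier of a statement while communicating far less than a witness. Kilian \cite{Kil92} built such arguments for NP from probabilistically checkable proofs (PCPs) and collision-resistant hashing. Gunn, Ju, Ma, and Zhandry \cite{GJMZ23} discovered that collision resistance is unnecessary when the parties can exchange qubits. The hash function can be replaced by a \emph{succinct quantum state commitment}, and these exist if one-way functions or pseudorandom unitaries do.

For QMA, where the witness is a quantum state, every known construction needs more than this. The protocol of \cite{GJMZ23} covers QMA only under the quantum PCP conjecture. The protocols of \cite{BKL+22,MNZ24,GKNV25,BLM26} have a classical verifier but rest on public-key assumptions. Two recent works avoid both the conjecture and public-key cryptography:
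\begin{itemize}
\item Bartusek and Malavolta \cite{BM26} assume collapsing hash functions, a strengthening of collision resistance, and use the code of the hash function.
\item Chiesa and Hu \cite{CH26} compile the quantum interactive oracle proof of Sun and Vidick \cite{SV26} in the quantum random oracle model.
\end{itemize}
This leaves open whether QMA has succinct arguments from one-way functions, or from any assumption not known to imply collision resistance. We show that it does. The assumption that \cite{GJMZ23} use for NP is enough for all of QMA.

\subsection{Results}

Throughout, $\lambda$ is the security parameter and $x$ is the instance.

\begin{theorem}\label{thm:intro}
Assume that succinct quantum state commitments exist. Then every problem in QMA has a three-message public-coin argument with completeness $1-\negl(\lambda)$, soundness error $\negl(\lambda)$, communication $\poly(\lambda)$, and verifier time $|x|\cdot\poly(\lambda)$, where $\poly$ depends only on the commitment. The protocol has no setup and makes black-box use of the commitment.

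In particular, such arguments exist if quantum-secure one-way functions exist, or if pseudorandom unitaries exist.
\end{theorem}

Here public-coin means that the verifier's only message is a uniformly random classical string. Black-box means that the parties only call the commitment unitary, its inverse, and their controlled versions.

\begin{remark}[Model]
As in \cite{BM26}, assumptions are made against non-uniform adversaries with quantum advice, and our reduction uses such advice. Our verifier stores $\poly(\lambda)$ qubits between messages. The verifiers of \cite{GJMZ23,CH26} also need quantum memory, but that of \cite{BM26} does not.
\end{remark}

The proof rests on a general fact about quantum state commitments. Consider an efficient experiment that touches a commitment only to verify an opening and, if it is valid, to operate on the message. In the \emph{ideal version} of the experiment, openings are still verified, but the operations are redirected to a separate register that nothing else can reach.

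\begin{theorem}[Informal, see Theorem~\ref{thm:ideal} and Corollary~\ref{cor:ideal}]\label{thm:intro-ideal}
The maximum acceptance probability of such an experiment, over all input states, exceeds that of its ideal version by at most $\negl(\lambda)$. The same holds for Merkle trees of commitments with local openings.
\end{theorem}

\paragraph{Discussion.}
Collapsing hash functions imply one-way functions. There is no fully black-box construction in the other direction, even with quantum reductions \cite{Sim98,HY20}, and pseudorandom unitaries are not known to imply even one-way functions (see \cite{Kre21}). Theorem~\ref{thm:intro} compares with the closest results as follows.
\begin{itemize}
\item \cite{BM26}: We obtain the same completeness, soundness, and efficiency guarantees from a weaker assumption, used as a black box.
\item \cite{CH26}: We replace the random oracle by an assumption in the plain model. Their compiler handles a general class of oracle proofs and has a straight-line extractor, and we claim neither property.
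\item \cite{GJMZ23}: We obtain their three-message argument for QMA from the same cryptographic assumption, without the quantum PCP conjecture.
\end{itemize}
What is new is the assumption and the way it is used. The passage from a constant number of messages to three follows known methods \cite{KW00,MW05,KKMV09,BQSY24}.

\subsection{Technical Outline}

A quantum state commitment encodes a message into two registers, a commitment $\reg C$ and an opening $\reg D$. It is binding if $\reg D$ alone computationally hides the message. When $\reg C$ is half as long as the message, a Merkle tree lets a prover commit to a long state with $\lambda$ qubits and open single positions later. For now, pretend that this is as good as depositing the state with the verifier, who may inspect a few positions or give the whole deposit back.

Every QMA problem can be verified by choosing $\beta\in\{X,Z\}$, measuring \emph{all} qubits of a witness in basis $\beta$, and checking that the outcome lies in a set $\Good_\beta$. If the witness is protected by an error-correcting code, it is enough to check that the outcome is close to $\Good_\beta$, which a classical PCP of proximity does with few queries. This is also the starting point of \cite{SV26}. The difficulty is that the prover must be bound to the witness before it learns $\beta$, and yet it must learn the whole outcome in order to write the proof of proximity.

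\paragraph{Idea I: Committing to a Pad Twice.}
The prover encrypts the encoded witness $\ket\phi$ under a superposition of one-time pads, keeping two copies of the key:
\[
\sum_{a,b}\ket{a,b}_{\reg K}\ket{a,b}_{\reg K'}\otimes X^aZ^b\ket\phi_{\reg B}.
\]
It commits to $\reg K$ and $\reg K'$. These two registers together contain the witness, so the verifier can measure any position of it in basis $\beta$. Call the string of all these outcomes $u$.

After learning $\beta$, the prover commits to a register $\reg Y$ holding the value $y$ of $\reg B$ in basis $\beta$. Decrypting $y$ with the key in $\reg K$ gives a string $v$, and the verifier can test $u=v$ at a random position. Since $v$ is determined by $\reg K$ and $\reg Y$, the verifier can now afford to return $\reg K'$. The prover uses it to decrypt $y$, and commits to the result $z$ together with a proof of proximity. The verifier can test $v=z$ and check the proof. With real deposits, the tests give
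\begin{equation}\label{eq:informal}
u\approx v\approx z\approx\text{a member of }\Good_\beta,
\end{equation}
where $u$ comes from a state fixed before $\beta$ was chosen. This is soundness.

\paragraph{Idea II: Optimizing over the Input State.}
With commitments in place of deposits, the strings in \eqref{eq:informal} are not defined, since a cheating prover may open only some positions, in incompatible ways. One can extract a committed state by rewinding \cite{GJMZ23}. But extraction removes the state from the commitment, which the prover can notice once $\reg K'$ is returned. In \cite{CH26}, returned commitments are handled by an online extractor that reads the random oracle's database.

We never simulate the whole interaction. We only prove inequalities that hold for \emph{every} input state, and these are what Theorem~\ref{thm:intro-ideal} provides. To see why that theorem holds, suppose that the real experiment has a noticeably larger optimum than the ideal one. By witness-preserving amplification we may take the optima to be nearly $1$ and nearly $0$. On the best real input, the two experiments can only differ if some opening is valid with noticeable probability. At that moment we can swap the message into the separate register, and binding guarantees that this goes unnoticed. We obtain an input that the ideal experiment accepts with noticeable probability, which is a contradiction.

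\paragraph{Idea III: Tracking One Number.}
Let $f$ be the distance to $\Good_\beta$, truncated so that it is efficiently computable. At several points of the protocol we define a number by a real experiment: stop the prover, extract from the commitments that determine $u$ (or $v$), measure, and take the expectation of $f$. Comparing two consecutive numbers involves only commitments that the verifier holds at both points. We idealize just those commitments, and then the comparison is an elementary statement about Hamming distance. Different comparisons idealize different commitments, and the one that spans the return of $\reg K'$ idealizes only $\reg K$ and $\reg Y$. The conclusions all concern real experiments, so they can be added up.

The extractor only has to be analyzed in the ideal setting. We give a short construction based on conservation of energy.

\paragraph{Putting Things Together.}
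If a prover passes all tests with probability close to $1$, the comparisons show that the state extracted before $\beta$ is revealed is close to good in both bases. No such state exists for a no-instance. This gives a protocol with a constant number of messages and a constant soundness gap. We compress it to three messages and repeat it in parallel.

\subsection{Related Work}

Quantum Merkle trees were proposed in \cite{CM24}. We take from \cite{GJMZ23} the definition and constructions of commitments, and the idea of swapping a committed message into an external register. Lemma~\ref{lem:swap} is a variant of their result that binding survives oracle access to operations on the message. Theorem~\ref{thm:ext} gives a guarantee of the kind obtained by state repair in \cite{CMSZ22}, by a different procedure. Optimal states are used as advice in the repetition theorems of \cite{BQSY24,BM26}.

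From \cite{SV26} we take the combination of two-basis verification, CSS codes, and proofs of proximity, and the idea of returning part of a state while keeping enough to fix the measurement outcomes. They return polylogarithmically many blocks of a quantum locally testable code. The doubled pad, which is a coherent form of teleportation (compare \cite{Gri19}), needs one return and no local testability. Finally, Mantri \cite{Man26} recently obtained classical verification of QMA from a random oracle, which concerns a different model and goal.

\subsection{AI Usage}
This paper, including its proofs, was written by an AI model. The proofs have not been machine-checked.

\section{Preliminaries}

Registers are written in sans-serif, and operators act as the identity on registers that are not mentioned. The norm $\|\cdot\|$ is the Euclidean or operator norm, and we sometimes omit the ket around a vector. The Pauli matrices are $X,Y,Z$. Basis $Z$ is the standard basis and basis $X$ is the Hadamard basis. We write $\dist$ for relative Hamming distance, with distance $1$ to the empty set. Instances have length at most polynomial in $\lambda$, and all bounds are meant for sufficiently large $\lambda$.

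A QPT adversary is a non-uniform family of polynomial-size circuits with an arbitrary polynomial-size advice state, and $\approx_c$ denotes indistinguishability by such adversaries. A unitary is \emph{efficient} if it has a polynomial-size circuit of arbitrary two-qubit gates, possibly with work qubits that start and end in $\ket0$. An adversary can hardwire the worst case for each $\lambda$. Hence the negligible bounds below hold uniformly over all circuits of a given polynomial size, and polynomially many of them can be summed.

\subsection{Succinct Arguments for QMA}

Let $L=(L_{\mathrm{yes}},L_{\mathrm{no}})$ be a promise problem with a QMA verifier of completeness $2/3$ and soundness $1/3$. A witness is \emph{valid} if this verifier accepts it with probability at least $2/3$.

\begin{definition}[Succinct Argument]
An argument for $L$ is a quantum interactive protocol with common input $(1^\lambda,x)$.
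\begin{itemize}
\item It has \emph{completeness} $c$ if, for $x\in L_{\mathrm{yes}}$, a polynomial-time prover holding polynomially many copies of a valid witness is accepted with probability at least $c$.
\item It has \emph{soundness error} $s$ if, for every sequence of instances in $L_{\mathrm{no}}$, every QPT prover is accepted with probability at most $s$.
\item It is \emph{succinct} if it exchanges $\poly(\lambda)$ qubits and the verifier takes time $|x|\cdot\poly(\lambda)$, for a polynomial that does not depend on $L$.
\end{itemize}
\end{definition}

\subsection{Quantum State Commitments}

\begin{definition}[Succinct Quantum State Commitment \cite{GJMZ23}]\label{def:qsc}
A succinct quantum state commitment is a uniform polynomial-size unitary circuit $\Com:\reg{MA}\to\reg{CD}$, where $\reg M$ has $2\lambda$ qubits and $\reg C$ has $\lambda$ qubits. Writing $J:=\Com\,(I_{\reg M}\otimes\ket0_{\reg A})$, we require \emph{binding}: for every family of states $\rho_{\reg{ME}}$ on polynomially many qubits,
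\[
\Tr_{\reg C}\bigl(J\rho_{\reg{ME}}J^\dagger\bigr)\approx_c
\Tr_{\reg C}\bigl(J(\ket0\!\bra0_{\reg M}\otimes\rho_{\reg E})J^\dagger\bigr).
\]
\end{definition}

This is the swap-binding game of \cite{GJMZ23} for senders that submit a valid commitment. They construct such commitments from one-way functions and from pseudorandom unitaries. The first construction is easy to recall. Quantum-secure one-way functions give a pseudorandom generator $k\mapsto(a_k,b_k)$ from $\lambda$ to $4\lambda$ bits \cite{HILL99,Zha12}. Set
\[
J\ket\psi=2^{-\lambda/2}\sum_k\ket k_{\reg C}\otimes X^{a_k}Z^{b_k}\ket\psi_{\reg D}.
\]
Tracing out $\reg C$ leaves a pseudorandom one-time pad, so both states in Definition~\ref{def:qsc} are indistinguishable from $2^{-2\lambda}I_{\reg D}\otimes\rho_{\reg E}$.

Binding enters our proofs only through the next lemma.

\begin{lemma}\label{lem:binding}
For every efficient unitary $A$ on $\reg{DE}$ there is an operator $A'$ on $\reg E$ such that
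$\|J^\dagger AJ-I_{\reg M}\otimes A'\|\le\negl(\lambda)$.
\end{lemma}
\begin{proof}
Let $A':=\bra0_{\reg M}J^\dagger AJ\ket0_{\reg M}$ and $\Gamma:=J^\dagger AJ-I_{\reg M}\otimes A'$. The expectations of $A$ in the two states of Definition~\ref{def:qsc} differ by exactly $\Tr(\Gamma\rho)$. The Hadamard tests for $A$ and $iA$ are efficient distinguishers, so the real and imaginary parts of $\Tr(\Gamma\rho)$ are negligible for every family $\rho$. Taking $\rho$ to be an extremal eigenvector of $\Gamma+\Gamma^\dagger$, and then of $i(\Gamma-\Gamma^\dagger)$, shows that both operators have negligible norm.
\end{proof}

\subsection{Proofs of Proximity}

\begin{lemma}[\cite{BGH+05,Mie09}]\label{lem:pcpp}
For every language $L'\in\mathrm P$ and constant $\eta>0$ there is a randomized classical verifier that gets $n$ in binary, runs in time $\polylog(n)$, makes $O(1)$ non-adaptive queries to a word $w\in\{0,1\}^n$ and a proof of length $\poly(n)$, and satisfies the following.
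\begin{itemize}
\item If $w\in L'$, it always accepts a proof that is computable from $w$ in polynomial time.
\item If $\dist(w,L'\cap\{0,1\}^n)>\eta$, it rejects every proof with probability at least $1/2$.
\end{itemize}
\end{lemma}

\section{Idealizing Commitments}

\subsection{A Single Commitment}

Let $P:=JJ^\dagger$ be the projector onto valid states of $\reg{CD}$, and let $\reg W$ be a new register of the same size as $\reg M$. For a unitary $G$ on $\reg{ME}$, define the \emph{access gate} and its \emph{ideal version} by
\[
\Acc[G]:=J\,G_{\reg{ME}}\,J^\dagger+(I-P),\qquad
\Acc^*[G]:=P\otimes G_{\reg{WE}}+(I-P).
\]
Both do nothing on invalid openings. On valid ones, the first applies $G$ to the committed message and the second applies it to $\reg W$.

\begin{definition}[Admissible Circuit]\label{def:admissible}
An admissible circuit $\cA$ on $\reg{CDE}$ is a product of polynomially many gates, each either an access gate or an \emph{ordinary} gate, meaning an efficient unitary on $\reg{DE}$. Its ideal version $\cA^*$ replaces every $\Acc[G]$ by $\Acc^*[G]$.

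Some qubits of $\reg{DE}$ are designated as ancillas and start in $\ket0$, and one qubit of $\reg E$ is the output. The \emph{input} consists of all non-ancilla qubits. It includes $\reg C$ and, for $\cA^*$, also $\reg W$. We write $\val(\cdot)$ for the maximum acceptance probability over all input states.
\end{definition}

The inverse of an access gate is an access gate, and so is an access gate controlled on $\reg E$. Both operations commute with taking the ideal version. We may therefore describe admissible circuits using coins and measurements on $\reg E$, which are purified as usual.

\begin{theorem}\label{thm:ideal}
Every admissible circuit satisfies $\val(\cA)\le\val(\cA^*)+\negl(\lambda)$.
\end{theorem}

The proof uses the witness-preserving amplification of Marriott and Watrous.

\begin{lemma}[{\cite[Theorem~3.3 and its proof]{MW05}}]\label{lem:mw}
Let $0\le b<a\le1$. There is an oracle circuit of size polynomial in $\lambda$, $1/(a-b)$, and the number of ancillas of its oracle $\cA$, with the following properties. It has the same input register as $\cA$. Apart from calls to $\cA$ and $\cA^\dagger$, it acts only on the ancillas and output qubit of $\cA$ and on new ancillas. Its value is at least $1-2^{-\lambda}$ if $\val(\cA)\ge a$, and at most $2^{-\lambda}$ if $\val(\cA)\le b$.
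\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:ideal}]
Suppose that $\val(\cA)-\val(\cA^*)$ is at least an inverse polynomial for infinitely many $\lambda$, and restrict to those. Apply Lemma~\ref{lem:mw} with suitable hardwired thresholds. The result is an admissible circuit $B$, and $B^*$ is the same oracle circuit applied to $\cA^*$. Let $\Pi_{\mathrm{in}}$ project the ancillas of $B$ onto zero, let $\Pi_{\mathrm{out}}$ project onto acceptance, and put
\[
Q:=\Pi_{\mathrm{in}}B^\dagger\Pi_{\mathrm{out}}B\,\Pi_{\mathrm{in}},\qquad
Q^*:=\Pi_{\mathrm{in}}(B^*)^\dagger\Pi_{\mathrm{out}}B^*\Pi_{\mathrm{in}}.
\]
We regard both as operators on $\reg{CDEW}$. Then $\|Q\|\ge1-2^{-\lambda}$ and $\|Q^*\|\le2^{-\lambda}$. A unit top eigenvector $\psi$ of $Q$ lies in the image of $\Pi_{\mathrm{in}}$, so $\|(B-B^*)\psi\|\ge1/2$.

Write $B=O_TA_T\cdots O_1A_1$ with access gates $O_t$ and ordinary gates $A_t$, some of which may be the identity. Let $U_t:=A_t\cdots A_1$. As in the hybrid argument of \cite{BBBV97},
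\[
B-U_T=\sum_{t=1}^T(O_TA_T\cdots O_{t+1}A_{t+1})(O_t-I)U_t,
\]
and $O_t-I=(O_t-I)P$ has norm at most $2$. The same holds for $B^*$ with the same $U_t$. Hence $\frac12\le4\sum_t\|PU_t\psi\|$, and some $U=U_t$ satisfies $\|PU\psi\|\ge1/(8T)$. Since $Q\succeq\frac12\ket\psi\!\bra\psi$,
\begin{equation}\label{eq:large}
\|PUQU^\dagger P\|\ge\frac1{128\,T^2}.
\end{equation}

Each of the three projectors in $Q$ is the average of the identity and a reflection, which is an ordinary gate. So $UQU^\dagger$ is the average of eight admissible circuits, whose ideal versions average to $UQ^*U^\dagger$. Define
\[
S:=J\,\SWAP_{\reg{MW}}\,J^\dagger,
\]
and note that $S^\dagger S=P$. Lemma~\ref{lem:swap} below, applied to the eight circuits, gives
\[
\|PUQU^\dagger P\|=\|SUQU^\dagger P\|\le\|PUQ^*U^\dagger S\|+\negl(\lambda)\le2^{-\lambda}+\negl(\lambda).
\]
This contradicts \eqref{eq:large}.
\end{proof}

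It remains to show that swapping the message into $\reg W$ turns a real circuit into its ideal version.

\begin{lemma}\label{lem:swap}
Every admissible circuit $B$ satisfies $\|SBP-PB^*S\|\le\negl(\lambda)$.
\end{lemma}
\begin{proof}
Write $B=O_TA_T\cdots O_1A_1$ as above. For $0\le s\le t\le T$ let $A_{t,s}:=A_t\cdots A_{s+1}$, with $A_{t,t}=I$. These are efficient unitaries on $\reg{DE}$, and $\SWAP_{\reg{MW}}$ commutes with every operator on $\reg E$. By Lemma~\ref{lem:binding},
\[
\nu:=\max_{s\le t}\|SA_{t,s}P-PA_{t,s}S\|
\]
is negligible. From the definitions we also have the exact identities
\begin{equation}\label{eq:intertwine}
S(O_t-I)=(O_t^*-I)S,\qquad O_t^*-I=(O_t^*-I)P.
\end{equation}

Fix a unit vector $\varphi_0$ in the image of $P$, and let $\varphi_t:=O_tA_t\varphi_{t-1}$ be the real run. Put $\kappa_0:=\varphi_0$ and $\kappa_t:=(O_t-I)A_t\varphi_{t-1}$. Each $\kappa_t$ lies in the image of $P$ and has norm at most $2$. We have the first equation below, and we take the second as a definition:
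\[
\varphi_t=\sum_{s\le t}A_{t,s}\kappa_s,\qquad \chi_t:=\sum_{s\le t}A_{t,s}S\kappa_s.
\]
Comparing the sums term by term gives
\begin{equation}\label{eq:termwise}
\|PA_t\chi_{t-1}-SA_t\varphi_{t-1}\|\le2T\nu,\qquad\|P\chi_T-S\varphi_T\|\le2(T+1)\nu.
\end{equation}
The vectors $\chi_t$ nearly follow the ideal run. Indeed, $\chi_t=A_t\chi_{t-1}+S\kappa_t$, so \eqref{eq:intertwine} gives
\[
O_t^*A_t\chi_{t-1}-\chi_t=(O_t^*-I)\bigl(PA_t\chi_{t-1}-SA_t\varphi_{t-1}\bigr),
\]
which has norm at most $4T\nu$. The ideal gates are unitary and $\chi_0=S\varphi_0$, so these errors add up to $\|B^*S\varphi_0-\chi_T\|\le4T^2\nu$. With the second bound in \eqref{eq:termwise}, we get $\|PB^*S\varphi_0-SB\varphi_0\|\le(4T^2+2T+2)\nu$.
\end{proof}

\subsection{Commitment Trees}\label{sec:trees}

A tree of depth $d=O(\log\lambda)$ has a node for each binary string $v$ of length at most $d$. Its message consists of $\lambda$-qubit registers $\reg C_i$, one for each leaf $i\in\{0,1\}^d$. To commit, the prover works upwards, applying $J$ to $\reg C_{v0}\reg C_{v1}$ to obtain $\reg C_v\reg D_v$. It sends the root register and keeps all the $\reg D_v$.

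To open leaf $i$, the prover places $\reg D_v$ in a message register $\reg D^{(|v|)}$, for each proper prefix $v$ of $i$. Let $G$ be an efficient unitary on a leaf and on a workspace that contains no root and no $\reg D^{(\ell)}$. The gate $\Acc_i[G]$ applies $\Com^\dagger$ down the path to $i$, applies $G$ controlled on all $d$ exposed registers $\reg A$ being zero, and applies $\Com$ back up the path. Equivalently, it is the nested gate $\Acc[\Acc[\cdots\Acc[G]\cdots]]$, where each inner gate acts on the appropriate half of the enclosing message.

The verifier \emph{fetches} leaf $i$ as follows. It announces the tree and the leaf, and receives the message registers. It applies $\Acc_i[X_{\reg F}\otimes\SWAP]$, where $\reg F$ is a fresh flag qubit and the swap exchanges the leaf with a fresh zero register. It then returns the message registers, and rejects unless $\reg F$ holds $1$. With an honest prover a fetch always succeeds. It leaves an honest commitment to the message with leaf $i$ replaced by zeros, so other leaves can be fetched afterwards.

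In the \emph{ideal version} of a tree, every node $v$ has its own input register $\reg C_v$. We write $\reg W_i$ for the register of leaf $i$, and define
\[
\Acc_i^*[G]:=P_i\otimes G_{\reg W_i}+(I-P_i),\qquad
P_i:=\bigotimes_{v\text{ a proper prefix of }i}P_{\reg C_v\reg D^{(|v|)}},
\]
where $G_{\reg W_i}$ acts on $\reg W_i$ and the workspace. All we will need is that $P_i$ is a projector that acts on no leaf register.

Let $\cT$ be a set of constantly many trees. A polynomial-size circuit is \emph{admissible for $\cT$} if it acts on their roots only through gates $\Acc_i[G]$. Its ideal version replaces all these gates by $\Acc_i^*[G]$. Roots of trees outside $\cT$ count as ordinary registers.

\begin{corollary}\label{cor:ideal}
Let $k$ and $c_0,\dots,c_k\in\mathbb R$ be constants, and let $\cA_1,\dots,\cA_k$ be admissible for $\cT$, with a common input register. If
\[
\sum_{j=1}^k c_j\Pr[\cA_j^*\text{ accepts }\sigma]\le c_0\quad\text{for every state }\sigma,
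\]
then
\[
\sum_{j=1}^k c_j\Pr[\cA_j\text{ accepts }\rho]\le c_0+\negl(\lambda)\quad\text{for every state }\rho.
\]
\end{corollary}
\begin{proof}
Let $\cA$ choose $j\ge1$ with probability proportional to $|c_j|$, run $\cA_j$, and negate the output if $c_j<0$. The acceptance probabilities of $\cA^*$ and $\cA$ are the same increasing affine function of the two sums. So it suffices to prove $\val(\cA)\le\val(\cA^*)+\negl(\lambda)$.

We idealize the internal nodes one at a time, parents before children. When $v$ is reached, $\reg C_v$ is already an input register, and it is touched only by the gates for leaves below $v$. Each of these is an access gate for $(\reg C_v,\reg D^{(|v|)})$, controlled on the validity projectors of the proper ancestors of $v$. The control acts on other registers and can be absorbed into $G$. All remaining gates are efficient and do not act on $\reg C_v$. The circuit is thus admissible in the sense of Definition~\ref{def:admissible}, and its ideal version, with $\reg W=\reg C_{v0}\reg C_{v1}$, is the next circuit in the sequence. By Theorem~\ref{thm:ideal}, each step lowers the value by at most a negligible amount. There are polynomially many steps, all the circuits obey one polynomial size bound, and the last is $\cA^*$.
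\end{proof}

\section{Extraction}

We next show that if a prover can open a random leaf of an ideal tree with probability $p$, then we can collect almost a $p$ fraction of the leaves in a single run.

\begin{definition}[Spot Check]
Let $\cT$ be a set of trees whose leaves are indexed by $j\in\{1,\dots,m\}$. An \emph{opening strategy} is a list of efficient unitaries $U_1,\dots,U_m$ that do not act on the roots of $\cT$. The circuit $\Spot$ chooses a uniform $j$, applies $U_j$, and accepts if fetching leaf $j$ succeeds.
\end{definition}

\begin{theorem}\label{thm:ext}
For every opening strategy and constant $\delta\in(0,1)$ there is a circuit $\Ext$, admissible for $\cT$ and with output registers $\reg O_1,\dots,\reg O_m$, such that:
\begin{itemize}
\item[(i)] $\Ext^*$ is equivalent to a procedure that first produces a classical set $\cS\subseteq\{1,\dots,m\}$ without acting on any $\reg W_j$ or $\reg O_j$, and then swaps $\reg W_j$ with $\reg O_j$ for each $j\in\cS$.
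\item[(ii)] On every input $\sigma$, we have $\E|\cS|/m\ge\Pr[\Spot^*\text{ accepts }\sigma]-\delta$.
\end{itemize}
\end{theorem}

The idea is to make the prover's success probability the dominant term of a Hamiltonian. It is then nearly conserved while a weaker term moves the leaves out.

\begin{proof}
Let $R_j:=U_j^\dagger P_jU_j$ and $R:=\frac1m\sum_jR_j$, so that $\Spot^*$ accepts with probability $p:=\Tr(R\sigma)$. Take flag qubits $\reg F_j$ and registers $\reg O_j$, all initially zero, and put $\Xi_j:=X_{\reg F_j}\otimes\SWAP_{\reg W_j\reg O_j}$. Set
\[
\tau:=\delta/2,\qquad T:=\lceil64m/\delta^4\rceil,\qquad \omega:=8T/\delta.
\]
Consider the process that repeats the following step $T$ times: choose a uniform $j$ and, if $\reg F_j$ holds $0$, apply
\begin{equation}\label{eq:evolution}
\exp\bigl(-i\tau(\omega R+R_j\otimes\Xi_j)\bigr)
\end{equation}
and measure $\reg F_j$. At any time, let $\cS$ be the set of indices whose flag holds $1$.

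\emph{Implementation.} The individual terms of the Hamiltonian generate the unitaries
\[
e^{-i\theta R_k}=U_k^\dagger\Acc_k^*[e^{-i\theta}I]\,U_k,\qquad
e^{-i\theta R_j\otimes\Xi_j}=U_j^\dagger\Acc_j^*[e^{-i\theta\Xi_j}]\,U_j.
\]
The norms of the terms sum to at most $\omega+1$, so the Trotter product with $h$ slices approximates \eqref{eq:evolution} within $O(\omega^2/h)$. Choose a polynomial $h$ for which the whole process changes by at most $\delta/4$ in trace distance. Let $\Ext$ be this Trotterized process with $\Acc$ in place of $\Acc^*$. It is admissible, and $\Ext^*$ is the Trotterized process itself.

\emph{Proof of (i).} Let $\Lambda$ swap $\reg W_j$ and $\reg O_j$ controlled on $\reg F_j$, for all $j$. It fixes the initial state, commutes with every $R_k$ and with the flag measurements, and satisfies $\Lambda\Xi_j\Lambda=X_{\reg F_j}$. So we may replace every $\Xi_j$ by $X_{\reg F_j}$ and apply $\Lambda$ once at the end. This holds for both the exact and the Trotterized process, and proves (i).

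\emph{Proof of (ii).} We analyze the exact process after this replacement, on a purified input. Each evolution conserves the expectation of $\omega R+R_j\otimes X_{\reg F_j}$, whose second term has norm at most $1$. It therefore changes the expectation of $R$ by at most $2/\omega$. Measuring a flag does not change that expectation on average. So before every step, the state $\varphi$ of the registers other than the flags satisfies
\begin{equation}\label{eq:energy}
\E\bra\varphi R\ket\varphi\ge p-2T/\omega=p-\delta/4.
\end{equation}

Fix $\varphi$, $\cS$, and the index $j$ chosen in a step, and let $q$ be the probability that the step sets a new flag. If $j\notin\cS$, expanding $\reg F_j$ in the Hadamard basis shows that $\sqrt q=\frac12\|(V_+-V_-)\varphi\|$, where $V_\pm:=e^{-i\tau(\omega R\pm R_j)}$. Applying Duhamel's formula twice gives
\[
\bigl\|e^{i\tau\omega R}V_\pm-(I\mp i\tau\widetilde R_j)\bigr\|\le\frac{\tau^2}2,
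\qquad\text{where}\quad
\widetilde R_j:=\frac1\tau\int_0^\tau e^{i\theta\omega R}R_je^{-i\theta\omega R}\,d\theta.
\]
Hence $\sqrt q\ge\tau\|\widetilde R_j\varphi\|-\tau^2/2$. Since $0\preceq\widetilde R_j\preceq I$, the following holds whether or not $j\in\cS$:
\[
\sqrt q\ge\tau\bigl(\bra\varphi\widetilde R_j\ket\varphi-\mathbf 1_{j\in\cS}-\tau/2\bigr).
\]
Now $\frac1m\sum_j\widetilde R_j=R$, because $R$ commutes with $e^{i\theta\omega R}$, and $j$ is independent of $(\varphi,\cS)$. Averaging, and using \eqref{eq:energy} and concavity of the square root, we find that in every step
\[
\sqrt{\Pr[\text{a new flag is set}]}\ge\tau\bigl(p-\E|\cS|/m-\delta/2\bigr).
\]
At most $m$ flags are ever set, so in some step the left side is at most $\sqrt{m/T}\le\tau\delta/4$. At that step $\E|\cS|/m\ge p-3\delta/4$, and $\cS$ never shrinks. The Trotter error costs another $\delta/4$.
\end{proof}

\section{Succinct Arguments for QMA}

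Fix a problem $L\in\mathrm{QMA}$, and set $\delta:=2^{-10}$.

\subsection{Verification in Two Bases}

We first put $L$ in a convenient form. The ingredients are known: two-basis Hamiltonians \cite{BL08,MN25}, their amplification and encoding \cite{SV26}, and quantum Reed--Solomon codes \cite{GGB99}. We prove the exact version we need.

\begin{lemma}\label{lem:twobases}
There are a polynomially bounded $N=2^s\ge8(|x|+\lambda)$, depending only on $|x|$ and $\lambda$, and sets $\Good_X,\Good_Z\subseteq\Sigma^N$ over the alphabet $\Sigma=\{0,1\}^s$, depending on $x$ and $\lambda$, such that the functions
\[
f_\beta(z):=\min\{1/8,\ \dist(z,\Good_\beta)\}
\]
satisfy the following. For a state on $sN$ qubits, let $z_\beta\in\Sigma^N$ denote the outcome of measuring it in basis $\beta$.
\begin{itemize}
\item[(i)] $f_\beta(z)$ is computable in polynomial time from $(x,1^\lambda,\beta,z)$.
\item[(ii)] If $x\in L_{\mathrm{yes}}$, then from copies of a valid witness one can efficiently prepare a state with $\Pr[z_\beta\in\Good_\beta]\ge1-\negl(\lambda)$ for both $\beta$.
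\item[(iii)] If $x\in L_{\mathrm{no}}$, then every state satisfies $\E f_X(z_X)+\E f_Z(z_Z)\ge1/16$.
\end{itemize}
\end{lemma}
\begin{proof}
\emph{Step 1: Separating the bases.}
Apply Kitaev's construction \cite{KSV02} to the amplified QMA verifier, then shift and rescale. This gives a local Hamiltonian $H=\sum_{j=1}^mw_jH_j$, with signed Pauli operators $H_j$, weights $w_j\ge0$, and $m$ and $w:=\sum_jw_j$ polynomially bounded. For yes-instances the history state, which can be prepared from copies of a witness, has energy at most $-2$. For no-instances $H\succeq2I$.

Add one qubit, and multiply by $Y$ on that qubit every term that has an odd number of $Y$ factors. The result is the direct sum of $H$ and its complex conjugate, so both guarantees persist. Now $H_j=A_jB_j$, where $A_j$ is a signed product of $Z$'s, $B_j$ is a product of $X$'s, and the two commute. With $D_j:=A_j-B_j$ we have $H_j=I-D_j^2/2$.

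For each $j$ add a qubit with Pauli operators $X_j,Z_j$. Let $\ket g,\ket e$ be the $+1$ and $-1$ eigenvectors of $(Z_j+X_j)/\sqrt2$, with phases such that $\sigma_j:=\ket g\!\bra e$ satisfies $\sigma_j+\sigma_j^\dagger=(Z_j-X_j)/\sqrt2$. For $\Delta\ge8m$ define
\[
G_j:=\Delta^2\sigma_j^\dagger\sigma_j+\Delta A_j(\sqrt2Z_j-I)+\Delta B_j(\sqrt2X_j-I),\qquad
H':=\sum_jw_j\bigl(I+\tfrac12G_j\bigr).
\]
As $\sigma_j^\dagger\sigma_j$ is a combination of $I,X_j,Z_j$, we can write $H'=H'_X+H'_Z$ with $H'_\beta$ diagonal in basis $\beta$. Expanding the definitions gives $H'=H+\frac12\sum_jw_j(G_j+D_j^2)$ and
\[
G_j+D_j^2=(\Delta\sigma_j+D_j)^\dagger(\Delta\sigma_j+D_j)-2\Delta(A_j+B_j)\sigma_j^\dagger\sigma_j.
\]
For a unit vector $\varphi$ let $\mu_j:=\|(\Delta\sigma_j+D_j)\varphi\|$. Then $\|\sigma_j\varphi\|\le(\mu_j+2)/\Delta$, so the last term has expectation at most $4(\mu_j+2)^2/\Delta\le\mu_j^2+32/\Delta$ in absolute value. Hence
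\[
-32/\Delta\le\bra\varphi(G_j+D_j^2)\ket\varphi\le2\mu_j^2+32/\Delta.
\]
In particular $H'\succeq H-(16w/\Delta)I$. For a yes-instance, let $\varphi_0$ be the (purified) history state with all $m$ new qubits in $\ket g$, and prepare
\[
\varphi:=\prod_k\exp\bigl(D_k(\sigma_k-\sigma_k^\dagger)/\Delta\bigr)\varphi_0
=\varphi_0-\frac1\Delta\sum_kD_k\sigma_k^\dagger\varphi_0+O(m^2/\Delta^2).
\]
Then $\|\varphi-\varphi_0\|=O(m/\Delta)$ and $\Delta\sigma_j\varphi=-D_j\varphi_0+O(m^2/\Delta)$, so $\mu_j=O(m^2/\Delta)$. Take $\Delta$ to be a large enough polynomial, and round the coefficients of $H'$ finely enough. We obtain $\bra\varphi H'\ket\varphi\le-1$ for yes-instances and $H'\succeq I$ for no-instances.

\emph{Step 2: Amplification.}
Let a hat denote the effect of Hadamard gates on all qubits. On two copies of the system, define
\[
M_Z:=H'_Z\otimes I+I\otimes\widehat{H'_X},\qquad M_X:=H'_X\otimes I+I\otimes\widehat{H'_Z}.
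\]
Each $M_\beta$ is diagonal in basis $\beta$. For yes-instances each has expectation at most $-1$ in $\varphi\otimes\widehat\varphi$, and for no-instances $M_X+M_Z\succeq2I$. Let $h$ be a polynomial integer bound on their norms, and take $r:=\lambda h^2$ such blocks. Measuring in basis $\beta$ gives an eigenvalue of $M_\beta$ for each block. Say that the outcome \emph{passes} if the average of these eigenvalues is at most $0$. For yes-instances, independent honest blocks pass with probability $1-e^{-\Omega(\lambda)}$, by Hoeffding's inequality.

For a no-instance, take any state of the $r$ blocks and let $p_\beta$ be its probability of passing in basis $\beta$. Measure each block in an independent uniform basis, and let $\xi_\beta$ be $2/r$ times the sum of the eigenvalues seen in basis $\beta$. Conditioned on earlier blocks, each block contributes at least $2/r$ to $\xi_X+\xi_Z$ in expectation. Azuma's inequality gives $\Pr[\xi_X+\xi_Z\le1]\le e^{-\Omega(\lambda)}$. On the other hand, $\xi_\beta$ alone can be sampled by measuring all blocks in basis $\beta$ and then keeping each with probability $1/2$. Hoeffding's inequality gives $\Pr[\xi_\beta\le1/2]\ge p_\beta-e^{-\Omega(\lambda)}$. By a union bound,
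\begin{equation}\label{eq:twobases}
p_X+p_Z\le1+e^{-\Omega(\lambda)}\le3/2.
\end{equation}

\emph{Step 3: Encoding.}
Choose $N=2^s\ge8(|x|+\lambda)$ to be at least twice the number of qubits in Step 2. Let $\cC$ be the Reed--Solomon code of polynomials of degree less than $3N/4$, evaluated on all of $\mathbb F_N$. It has distance greater than $N/4$, and up to $N/8$ errors can be found efficiently from the syndrome. Its dual consists of the polynomials of degree less than $N/4$, so $\cC^\perp\subseteq\cC$. Obtain $\cC_Z\subseteq\Sigma^N$ by writing symbols in a basis of $\mathbb F_N$ over $\mathbb F_2$, and $\cC_X$ by using the trace-dual basis. Then $\cC_X^\perp\subseteq\cC_Z$ as binary codes, so they define a CSS code with $sN/2$ logical qubits. Its logical operators of type $\beta$ define a linear map $\dec_\beta$, and measuring an encoded state in basis $\beta$ gives a word $z\in\cC_\beta$ for which $\dec_\beta(z)$ is the logical outcome. Ignoring surplus logical qubits, set
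\[
\Good_\beta:=\{z\in\cC_\beta:\dec_\beta(z)\text{ passes}\}.
\]
Unique decoding gives (i), and encoding the honest blocks gives (ii).

For (iii), take any state on $sN$ qubits. Measure both syndromes, apply the Pauli corrections found by the two decoders (none if a decoder fails), and keep the logical qubits. The stabilizers and logical operators of type $\beta$ commute with the measurement of the other syndrome and with the correction derived from it. So measuring the logical state in basis $\beta$ is equivalent to sampling $z_\beta$, correcting it classically, and applying $\dec_\beta$. The result passes whenever $f_\beta(z_\beta)<1/8$. By \eqref{eq:twobases}, $\sum_\beta\Pr[f_\beta(z_\beta)=1/8]\ge1/2$, which implies (iii).
\end{proof}

\begin{lemma}\label{lem:prox}
There is a classical \emph{proximity test} that, given $(x,1^\lambda,\beta)$, runs in time $(|x|+\lambda)\,\polylog(N)$ and makes $O(1)$ non-adaptive queries to $z\in\Sigma^N$ and to a proof $\pi$ of polynomial length. If $z\in\Good_\beta$, it always accepts an efficiently computable proof $\pi(z)$. If $\dist(z,\Good_\beta)>\delta$, it rejects every proof with probability at least $1/2$.
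\end{lemma}
\begin{proof}
Let $c\in\cC_Z$ be the codeword whose polynomial has the bits of a self-delimiting encoding of $(x,1^\lambda,\beta)$ as coefficients. Let $w$ be the concatenation of $c$ and $z$, with each symbol replaced by its $N$-bit Hadamard encoding. Let $L'$ consist of all such words with $z\in\Good_\beta$, over all $(x,\lambda,\beta)$. By Lemma~\ref{lem:twobases}(i), $L'\in\mathrm P$.

The test runs the verifier of Lemma~\ref{lem:pcpp} on $w$ with $\eta=\delta/4$. It answers a query to $w$ by reading one symbol of $z$ or by evaluating the polynomial once. Suppose that $\dist(z,\Good_\beta)>\delta$. Members of $L'$ with the same $c$ are at distance more than $\delta/4$ from $w$, and members of the same length with a different $c$ are at distance more than $1/16$. So the test rejects with probability at least $1/2$.
\end{proof}

\subsection{Protocol Description}\label{sec:protocol}

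The protocol has three stages and four trees, named after the registers $\reg K,\reg K',\reg Y,\reg T$ to which they commit. Leaves are padded to $\lambda$ qubits, and the verifier ignores the padding.
\begin{itemize}
\item[(i)] The prover prepares the state $\ket\phi$ of Lemma~\ref{lem:twobases}(ii) in a register $\reg B$, and then
\begin{equation}\label{eq:padded}
2^{-sN}\sum_{a,b\in\Sigma^N}\ket{a,b}_{\reg K}\ket{a,b}_{\reg K'}\otimes X^aZ^b\ket\phi_{\reg B}.
\end{equation}
It commits separately to $\reg K$ and $\reg K'$, with $(a_i,b_i)$ in leaf $i$, and sends both roots.
\item[(ii)] The verifier sends $\beta\in\{X,Z\}$. If $\beta=X$, the prover applies Hadamard gates to $\reg B$. It then copies the standard-basis value $y$ of $\reg B$ into a new register $\reg Y$ with CNOT gates. It commits to $\reg Y$, with $y_i$ in leaf $i$, and sends the root.
\item[(iii)] The verifier returns the root of $\reg K'$, and the prover undoes that commitment. From $\reg K'$ and $\reg B$ it reversibly computes $(z,\pi(z))$ into a new register $\reg T$, where $z=y\oplus a$ if $\beta=Z$ and $z=y\oplus b$ if $\beta=X$. It commits to $\reg T$, with one symbol of $z$ or one bit of $\pi$ per leaf, and sends the root.
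\end{itemize}

For a given $\beta$, we define three measurements on the leaves, with outcomes $u,v,z\in\Sigma^N$. In each, the $i$-th symbol depends only on leaves with index $i$.
\begin{itemize}
\item $u$ is read from $\reg K$ and $\reg K'$. Each qubit of $\reg B$ has key qubits $\reg a,\reg b$ in $\reg K$ and $\reg a',\reg b'$ in $\reg K'$. The corresponding bit of $u$ is the outcome of
\[
\overline Z:=X_{\reg b}X_{\reg b'}\quad\text{if }\beta=Z,\qquad
\overline X:=X_{\reg a}X_{\reg a'}Z_{\reg b}\quad\text{if }\beta=X.
\]
\item $v$ is read from $\reg K$ and $\reg Y$. It is $y\oplus a$ if $\beta=Z$ and $y\oplus b$ if $\beta=X$, where only the two strings involved are measured, in the standard basis.
\item $z$ is read from $\reg T$ in the standard basis, as is $\pi$.
\end{itemize}
For fixed $\beta$ these measurements commute.

At the start, the verifier privately chooses a uniform $\beta$ and one of the seven tests below, also uniformly. It runs the protocol up to the indicated stage, performs the test, and halts with its verdict. Leaves are fetched one after another, each at most once.

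\begin{center}
\begin{tabular}{ccl}
Test & After stage & Action\\\hline
1 & (i) & Fetch a uniform leaf among those of $\reg K$ and $\reg K'$.\\
2 & (ii) & Fetch a uniform leaf among those of $\reg K$ and $\reg K'$.\\
3 & (ii) & For a uniform $i$, fetch leaf $i$ of $\reg K,\reg K',\reg Y$ and check $u_i=v_i$.\\
4 & (ii) & Fetch a uniform leaf among those of $\reg K$ and $\reg Y$.\\
5 & (iii) & Fetch a uniform leaf among those of $\reg K$ and $\reg Y$.\\
6 & (iii) & For a uniform $i$, fetch leaf $i$ of $\reg K,\reg Y,\reg T$ and check $v_i=z_i$.\\
7 & (iii) & Run the proximity test on $(z,\pi)$, fetching the leaves it queries.
\end{tabular}
\end{center}

There are $O(1)$ fetches and hence $O(1)$ messages. A fetch involves $O(\log N)$ opening registers and calls to $\Com$ or $\Com^\dagger$. Since $N$ is polynomial in $\lambda$, any $\polylog(N)$ factor is eventually below $\lambda$. The protocol is therefore succinct. The statement checked in Test 7 does not mention $\Com$, which both parties use only as a black box.

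\subsection{Analysis}

\begin{theorem}\label{thm:base}
The protocol of Section~\ref{sec:protocol} has completeness $1-\negl(\lambda)$ and soundness error $1-2^{-11}$.
\end{theorem}
\begin{proof}
\emph{Completeness.} Honest fetches always succeed. For each qubit $\reg q$ of $\reg B$, with key qubits $\reg a,\reg b,\reg a',\reg b'$, the state \eqref{eq:padded} is fixed by
\[
X_{\reg a}X_{\reg a'}X_{\reg q}=\overline X\,Z_{\reg b}X_{\reg q}
\qquad\text{and}\qquad
X_{\reg b}X_{\reg b'}Z_{\reg a}Z_{\reg q}=\overline Z\,Z_{\reg a}Z_{\reg q}.
\]
This follows from the one-qubit identities $X\cdot X^aZ^b=X^{a\oplus1}Z^b$ and $(-1)^aZ\cdot X^aZ^b=X^aZ^{b\oplus1}$. Stage (ii) copies the value of $\reg q$ in basis $\beta$ into $\reg Y$, so $u=v$ with certainty and Test 3 passes. Test 6 passes by construction. Finally, $z$ is distributed as a measurement of $\ket\phi$ in basis $\beta$, so Test 7 passes with probability $1-\negl(\lambda)$.

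\emph{Soundness.} Fix a no-instance and a QPT prover. After purification, each move of the prover is an efficient unitary that depends on the verifier's classical messages so far and does not act on roots that the verifier holds. We regard all four root registers as present from the start, and as belonging to the prover until they are sent.

Fix $\beta$. Let $\Test_j$ be the circuit that performs Test $j$, including the prover's replies, and let $\varepsilon_j^\beta$ be its rejection probability on the state reached at the end of the corresponding stage. The verifier rejects with overall probability $\varepsilon:=\frac1{14}\sum_{\beta,j}\varepsilon_j^\beta$.

For $j\in\{1,2,4,5\}$, the circuit $\Test_j$ is a spot check on two trees, and the prover's replies form an opening strategy. Let $\Est_j$ run the extractor of Theorem~\ref{thm:ext} for this strategy, and measure on its output registers the string $u$ (if $j\in\{1,2\}$) or $v$ (if $j\in\{4,5\}$). It then accepts with probability equal to $f_\beta$ of that string. By Lemma~\ref{lem:twobases}(i), it has polynomial size. Let $d_j^\beta$ be its acceptance probability on the state at the end of the corresponding stage. All these quantities refer to real commitments.

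Adding the four inequalities of Lemma~\ref{lem:chain} below gives
\begin{equation}\label{eq:upper}
d_1^\beta\le4\sum_{j=1}^7\varepsilon_j^\beta+15\delta+\negl(\lambda).
\end{equation}
Neither the state after stage (i) nor the prover's replies in Test 1 depend on $\beta$. So the extractor in $\Est_1$ outputs the same state for both values of $\beta$. On that state, the $sN$ pairs $(\overline X,\overline Z)$ act on disjoint qubits and each pair anticommutes. They are thus the Pauli operators of $sN$ virtual qubits, and $u$ is the outcome of measuring those qubits in basis $\beta$. Lemma~\ref{lem:twobases}(iii) and \eqref{eq:upper} now give
\[
\frac1{16}\le d_1^X+d_1^Z\le56\,\varepsilon+30\delta+\negl(\lambda).
\]
With $\delta=2^{-10}$, this implies $\varepsilon\ge2^{-11}$.
\end{proof}

We keep the notation of this proof for the remaining lemma.

\begin{lemma}\label{lem:chain}
Fix $\beta$ and omit it from the notation. Up to negligible additive terms,
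\begin{align}
d_1&\le d_2+2\varepsilon_1+2\varepsilon_2+4\delta,\label{eq:c1}\\
d_2&\le d_4+2\varepsilon_2+\varepsilon_3+2\varepsilon_4+4\delta,\label{eq:c2}\\
d_4&\le d_5+2\varepsilon_4+2\varepsilon_5+4\delta,\label{eq:c3}\\
d_5&\le2\varepsilon_5+\varepsilon_6+\varepsilon_7+3\delta.\label{eq:c4}
\end{align}
\end{lemma}
\begin{proof}
We begin with two facts about the ideal circuits. Let $\sigma$ be any state on which one of them is run, with all trees that it accesses idealized. Write $d_j^*$ for the acceptance probability of $\Est_j^*$ and $\varepsilon_j^*$ for the rejection probability of $\Test_j^*$. Let $u,v,z$ be the outcomes of measuring the leaf registers of $\sigma$ directly. Note that $f$ is $1$-Lipschitz with respect to $\dist$.

First, the estimates are accurate:
\begin{equation}\label{eq:accurate}
\begin{aligned}
|d_j^*-\E f(u)|&\le2(\varepsilon_j^*+\delta)&&\text{for }j\in\{1,2\},\\
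|d_j^*-\E f(v)|&\le2(\varepsilon_j^*+\delta)&&\text{for }j\in\{4,5\}.
\end{aligned}
\end{equation}
Indeed, by Theorem~\ref{thm:ext}(i), producing $\cS$ does not change the average state of the leaves. Condition on $\cS$, and call a position $i$ complete if both of its leaves are in $\cS$. The string measured on the leaves before the swaps and the string measured on the outputs after the swaps have the same distribution on the complete positions. So their expected values of $f$ differ by at most the fraction of incomplete positions, which is at most $(2N-|\cS|)/N$. By Theorem~\ref{thm:ext}(ii), this has expectation at most $2(\varepsilon_j^*+\delta)$.

Second, the remaining tests are sound:
\begin{equation}\label{eq:tests}
\E f(u)\le\E f(v)+\varepsilon_3^*,\qquad
\E f(v)\le\E f(z)+\varepsilon_6^*,\qquad
\E f(z)\le\delta+\varepsilon_7^*.
\end{equation}
Indeed, neither the prover's unitaries nor the projectors $P_i$ act on a leaf register. If all fetches succeed, the verifier therefore performs its check on the original leaves, and otherwise it rejects. So an ideal test rejects at least as often as the same check performed directly on the leaves. This gives $\varepsilon_3^*\ge\E\dist(u,v)$, $\varepsilon_6^*\ge\E\dist(v,z)$, and, by Lemma~\ref{lem:prox}, $\varepsilon_7^*\ge\frac12\Pr[f(z)>\delta]$. As $f$ is $1$-Lipschitz and at most $1/8$, \eqref{eq:tests} follows.

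We now apply Corollary~\ref{cor:ideal} four times. In each case we name the set $\cT$ and the circuits, and check the starred inequality for every ideal input. The corollary then gives the real inequality for every input, including the state that occurs in the protocol. Let $U$ and $U'$ be the prover's unitaries in stages (ii) and (iii).
\begin{itemize}
\item For \eqref{eq:c1}, take $\cT=\{\reg K,\reg K'\}$ and the state after stage (i). The circuits are $\Est_1$ and $\Test_1$, together with $\Est_2$ and $\Test_2$ each preceded by $U$. They are admissible because $U$ does not act on these two roots. In the ideal versions $U$ does not act on the leaves, so $\E f(u)$ is the same before and after it. Apply \eqref{eq:accurate} before $U$ with $j=1$, and after $U$ with $j=2$.
\item For \eqref{eq:c2}, take $\cT=\{\reg K,\reg K',\reg Y\}$ and the state after stage (ii). The circuits are $\Est_2$, $\Est_4$, $\Test_2$, $\Test_3$, and $\Test_4$. Combine \eqref{eq:accurate} for $j=2,4$ with the first bound in \eqref{eq:tests}.
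\item For \eqref{eq:c3}, take $\cT=\{\reg K,\reg Y\}$ and the state after stage (ii). The circuits are $\Est_4$ and $\Test_4$, together with $\Est_5$ and $\Test_5$ each preceded by $U'$. The prover may act arbitrarily on the returned root of $\reg K'$, but that tree is not in $\cT$, so the circuits are admissible. In the ideal versions $U'$ preserves $\E f(v)$. Apply \eqref{eq:accurate} before $U'$ with $j=4$, and after $U'$ with $j=5$.
\item For \eqref{eq:c4}, take $\cT=\{\reg K,\reg Y,\reg T\}$ and the state after stage (iii). The circuits are $\Est_5$, $\Test_5$, $\Test_6$, and $\Test_7$. Combine \eqref{eq:accurate} for $j=5$ with the last two bounds in \eqref{eq:tests}.\qedhere
\end{itemize}
\end{proof}

\subsection{Putting Things Together}

Bostanci, Qian, Spooner, and Yuen \cite{BQSY24}, building on \cite{KW00,MW05,KKMV09}, showed that quantum arguments can be compressed to three messages and made public-coin. We include a direct proof for our protocol, to make it evident that succinctness is preserved.

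\begin{lemma}\label{lem:three}
Assuming succinct quantum state commitments, $L$ has a succinct three-message public-coin argument with completeness $1-\negl(\lambda)$ and constant soundness error $\gamma<1$, which uses the commitment as a black box.
\end{lemma}
\begin{proof}
Pad the protocol of Section~\ref{sec:protocol} so that the prover always sends $r=O(1)$ messages, with $r+1$ a power of two, and purify both parties. In round $t$ the prover applies a unitary $A_t$ to its own register and a message register $\reg Q$. The verifier then applies a unitary $V_t$ to $\reg Q$ and its register $\reg V$, which starts in $\ket0$ and contains the output qubit. The verifier uncomputes its scratch space, so $\reg V$ holds only its coins, the messages, and the data fetched from them. Thus $\reg V$ and $\reg Q$ have $\poly(\lambda)$ qubits, and $V_t$ has size $|x|\cdot\poly(\lambda)$.

Let $\psi_0$ be the honest initial state and $\psi_t:=V_tA_t\psi_{t-1}$. In the new protocol, the prover prepares
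\[
\frac1{\sqrt{r+1}}\sum_{t=0}^r\ket t_{\reg L}\ket t_{\reg L'}\ket{\psi_t}
\]
and sends $\reg L$ and $\reg V$. The verifier sends a uniform $t\in\{0,\dots,r\}$.
\begin{itemize}
\item If $t=0$, the verifier measures $\reg L$ and $\reg V$. It rejects if $\reg L$ holds $0$ and $\reg V$ is nonzero, or if $\reg L$ holds $r$ and the output qubit indicates rejection.
\item If $t\ge1$, the prover applies $A_t$ controlled on $\reg L'$ holding $t-1$, and sends $\reg L'$ and $\reg Q$. The verifier XORs $\reg L$ into $\reg L'$ and applies $V_t$ controlled on $\reg L$ holding $t-1$. It rejects if a measurement finds $\reg L$ in the state $(\ket{t-1}-\ket t)/\sqrt2$.
\end{itemize}
For an honest prover and $t\ge1$, branches $t-1$ and $t$ both end in $\ket0_{\reg L'}\ket{\psi_t}$, so the verifier never rejects. For $t=0$ it rejects with negligible probability. Succinctness and the black-box property are inherited.

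For soundness, fix a no-instance and suppose that, for infinitely many $\lambda$, a QPT prover is rejected with probability at most $\eta^2$ on every challenge. Write its purified initial state as $\sum_t\ket t_{\reg L}\ket{\varphi_t}$. Let $\widetilde A_t$ be its response unitary, and let $N_t$ XOR the value $t$ into $\reg L'$. Challenge $t\ge1$ is rejected with probability
\[
\tfrac12\bigl\|V_tN_{t-1}\widetilde A_t\varphi_{t-1}-N_t\widetilde A_t\varphi_t\bigr\|^2.
\]
So $\|\varphi_t-E_t\varphi_{t-1}\|\le2\eta$, where $E_t:=(N_t\widetilde A_t)^\dagger V_t(N_{t-1}\widetilde A_t)$. Let $\varphi:=\ket0\!\bra0_{\reg V}\varphi_0$. Challenge $0$ shows that $\|\varphi-\varphi_0\|\le\eta$ and that the rejecting part of $\varphi_r$ has norm at most $\eta$. Therefore $\|\varphi_t-E_t\cdots E_1\varphi\|\le(2r+1)\eta$ for all $t$. Some $\varphi_t$ has norm at least $(r+1)^{-1/2}$, so $\|\varphi\|\ge(r+1)^{-1/2}-(2r+1)\eta$.

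Consider the prover for the original protocol whose advice is $\varphi/\|\varphi\|$ without the zero register $\reg V$. In round $t$ it applies $N_{t-1}\widetilde A_t$ before sending $\reg Q$, and $(N_t\widetilde A_t)^\dagger$ after getting it back. It is rejected with probability at most
\[
\left(\frac{(2r+2)\eta}{(r+1)^{-1/2}-(2r+1)\eta}\right)^2.
\]
For a small enough constant $\eta$ this is below $2^{-11}$, contradicting Theorem~\ref{thm:base}. So we may take $\gamma=1-\eta^2/(r+1)$.
\end{proof}

The last ingredient is the parallel repetition theorem of the same work.

\begin{lemma}[{\cite[Theorem~1.1]{BQSY24}}]\label{lem:parallel}
Consider a three-message quantum protocol with a polynomial-size verifier, in which every QPT prover is accepted with probability at most $\gamma$. For every polynomial $k$, a QPT prover makes all of $k$ parallel copies accept with probability at most $\gamma^k+\negl(\lambda)$.
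\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
Run $\lambda$ copies of the protocol of Lemma~\ref{lem:three} in parallel, and accept if all of them accept. The result has three messages and public coins, is succinct, and uses the commitment as a black box. The honest prover uses separate witness copies in each, so completeness is $1-\negl(\lambda)$. By Lemma~\ref{lem:parallel}, the soundness error is $\gamma^\lambda+\negl(\lambda)=\negl(\lambda)$. The last sentence of the theorem follows from the constructions of \cite{GJMZ23} recalled after Definition~\ref{def:qsc}.
\end{proof}

\phantomsection
\addcontentsline{toc}{section}{References}
\begin{thebibliography}{KKMV09}

\bibitem[BBBV97]{BBBV97} C.~Bennett, E.~Bernstein, G.~Brassard, and U.~Vazirani. Strengths and weaknesses of quantum computing. \emph{SIAM J. Comput.}, 26(5), 1997.

\bibitem[BGH+05]{BGH+05} E.~Ben-Sasson, O.~Goldreich, P.~Harsha, M.~Sudan, and S.~Vadhan. Short PCPs verifiable in polylogarithmic time. In \emph{CCC}, 2005.

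\bibitem[BKL+22]{BKL+22} J.~Bartusek, Y.~T. Kalai, A.~Lombardi, F.~Ma, G.~Malavolta, V.~Vaikuntanathan, T.~Vidick, and L.~Yang. Succinct classical verification of quantum computation. In \emph{CRYPTO}, 2022.

\bibitem[BL08]{BL08} J.~Biamonte and P.~Love. Realizable Hamiltonians for universal adiabatic quantum computers. \emph{Phys. Rev. A}, 78, 2008.

\bibitem[BLM26]{BLM26} J.~Bartusek, J.~Liu, and G.~Malavolta. A modular approach to succinct arguments for QMA. In \emph{EUROCRYPT}, 2026. arXiv:2606.10408.

\bibitem[BM26]{BM26} J.~Bartusek and G.~Malavolta. Succinct arguments for QMA from collapsing hash functions. arXiv:2609.35633, 2026.

\bibitem[BQSY24]{BQSY24} J.~Bostanci, L.~Qian, N.~Spooner, and H.~Yuen. An efficient quantum parallel repetition theorem and applications. In \emph{STOC}, 2024. arXiv:2311.10681.

\bibitem[CH26]{CH26} A.~Chiesa and Z.~Hu. Succinct arguments for QMA in the quantum random oracle model. arXiv:2609.37429, 2026.

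\bibitem[CM24]{CM24} L.~Chen and R.~Movassagh. Quantum Merkle trees. \emph{Quantum}, 8, 2024.

\bibitem[CMSZ22]{CMSZ22} A.~Chiesa, F.~Ma, N.~Spooner, and M.~Zhandry. Post-quantum succinct arguments: Breaking the quantum rewinding barrier. In \emph{FOCS 2021}, 2022.

\bibitem[GGB99]{GGB99} M.~Grassl, W.~Geiselmann, and T.~Beth. Quantum Reed--Solomon codes. In \emph{AAECC}, 1999.

\bibitem[GJMZ23]{GJMZ23} S.~Gunn, N.~Ju, F.~Ma, and M.~Zhandry. Commitments to quantum states. In \emph{STOC}, 2023. arXiv:2210.05138.

\bibitem[GKNV25]{GKNV25} S.~Gunn, Y.~T. Kalai, A.~Natarajan, and \'A.~Vill\'anyi. Classical commitments to quantum states. In \emph{STOC}, 2025.

\bibitem[Gri19]{Gri19} A.~B. Grilo. A simple protocol for verifiable delegation of quantum computation in one round. In \emph{ICALP}, 2019.

\bibitem[HILL99]{HILL99} J.~H{\aa}stad, R.~Impagliazzo, L.~Levin, and M.~Luby. A pseudorandom generator from any one-way function. \emph{SIAM J. Comput.}, 28(4), 1999.

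\bibitem[HY20]{HY20} A.~Hosoyamada and T.~Yamakawa. Finding collisions in a quantum world: Quantum black-box separation of collision-resistance and one-wayness. In \emph{ASIACRYPT}, 2020.

\bibitem[Kil92]{Kil92} J.~Kilian. A note on efficient zero-knowledge proofs and arguments. In \emph{STOC}, 1992.

\bibitem[KKMV09]{KKMV09} J.~Kempe, H.~Kobayashi, K.~Matsumoto, and T.~Vidick. Using entanglement in quantum multi-prover interactive proofs. \emph{Computational Complexity}, 18(2), 2009.

\bibitem[Kre21]{Kre21} W.~Kretschmer. Quantum pseudorandomness and classical complexity. In \emph{TQC}, 2021.

\bibitem[KSV02]{KSV02} A.~Kitaev, A.~Shen, and M.~Vyalyi. \emph{Classical and Quantum Computation}. AMS, 2002.

\bibitem[KW00]{KW00} A.~Kitaev and J.~Watrous. Parallelization, amplification, and exponential time simulation of quantum interactive proof systems. In \emph{STOC}, 2000.

\bibitem[Man26]{Man26} A.~Mantri. Classical verification of quantum computation without structure. arXiv:2612.25138, 2026.

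\bibitem[Mie09]{Mie09} T.~Mie. Short PCPPs verifiable in polylogarithmic time with $O(1)$ queries. \emph{Ann. Math. Artif. Intell.}, 56, 2009.

\bibitem[MN25]{MN25} H.~Ma and A.~Natarajan. Two bases suffice for QMA$_1$-completeness. Preprint, 2025.

\bibitem[MNZ24]{MNZ24} T.~Metger, A.~Natarajan, and T.~Zhang. Succinct arguments for QMA from standard assumptions via compiled nonlocal games. In \emph{FOCS}, 2024.

\bibitem[MW05]{MW05} C.~Marriott and J.~Watrous. Quantum Arthur--Merlin games. \emph{Computational Complexity}, 14(2), 2005.

\bibitem[Sim98]{Sim98} D.~Simon. Finding collisions on a one-way street: Can secure hash functions be based on general assumptions? In \emph{EUROCRYPT}, 1998.

\bibitem[SV26]{SV26} B.~Sun and T.~Vidick. Probabilistically checking quantum proofs, with interaction. In \emph{CCC}, 2026. arXiv:2606.09588.

\bibitem[Zha12]{Zha12} M.~Zhandry. How to construct quantum random functions. In \emph{FOCS}, 2012.

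\end{thebibliography}
\end{document}
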